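\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\newcommand{\qk}{\mathbf k}
\newcommand{\sP}{\mathcal P}
\newcommand{\sC}{\mathcal C}
\DeclareMathOperator{\ind}{ind}
\numberwithin{equation}{section}

\begin{document}

\title[The Willmore landscape of spheres]{A dynamic approach\\ to the Willmore landscape of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the regular homotopy classes of immersed spheres in $\RR^3$ with Willmore energy at most $\omega$. To this end we deform the mean curvature half-density, subject to a spectral closing condition, in place of the immersion. There are six classes for $12\pi<\omega<16\pi$ and there is one for $\omega=16\pi$. This answers a question of M\"ader-Baumdicker and Seidel. For larger $\omega$, there are three classes in a window above each multiple $4\pi n$, and one class between the windows. The windows are never empty and have length $O(n^{-2})$.
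\end{abstract}

\maketitle

\section{Introduction and main results}

This article is concerned with smooth immersions $f\colon S^2\to\RR^3$, their Willmore energy and its sublevel sets,
\[
W(f)=\int_{S^2}H^2\,dA_f,\qquad I(\omega)=\{f: W(f)\le\omega\}.
\]
Here $H$ is the mean curvature, equal to $1$ on the unit sphere with outer normal. The path components of $I(\omega)$ are called its \emph{classes}. Without an energy bound, any two immersed spheres are regularly homotopic \cite{Smale}. The classes of $I(\omega)$ record how much bending such a homotopy requires.

For closed planar curves, Dall'Acqua, Langer and Rupp \cite{DLR}, following Wen \cite{Wen}, decrease a bending energy by evolving the inclination angle rather than the curve. This lowers the order of the problem. In exchange there are finitely many closing conditions, which must be shown to be nondegenerate and are then enforced by nonlocal Lagrange multipliers. We carry this idea over to spheres. If $f$ is parametrized conformally, with metric $e^{2u}g_{S^2}$, its \emph{potential} $U=He^u$ satisfies
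\[
W(f)=\int_{S^2}U^2\,dA=\|U\|^2 .
\]
The angle is replaced by a spinor $\psi$ solving $D\psi=U\psi$, where $D$ is the Dirac operator of the round sphere. Let $\lambda_k(U)$, $k\in\ZZ$, be the eigenvalues of $D-U$ in nondecreasing order and with quaternionic multiplicity, labelled continuously in $U$ so that $\lambda_0(0)<0<\lambda_1(0)$. The closing condition is the single equation
\begin{equation}\label{eq:closing}
\lambda_k(U)=0\quad\text{for some }k\in\ZZ .
\end{equation}
We call each such $k$ an \emph{index} of $U$ and of $f$, and write $\ind U$ for the set of indices. Reversing the orientation replaces $k$ by $1-k$. For $k\ge1$ we evolve $U=U_+-U_-$ by
\begin{equation}\label{eq:flow}
\partial_tU=-U+\Lambda U_+,\qquad \Lambda(t)=\frac{\int U|\psi|^2\,dA}{\int U_+|\psi|^2\,dA},
\end{equation}
where the multiplier $\Lambda$ preserves \eqref{eq:closing}. Flows of the potential were introduced, as a numerical method, by Crane, Pinkall and Schr\"oder \cite{CPS}.

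For $4\pi\le\omega\le8\pi$ there are two classes. This follows from the convergence of the Willmore flow \cite{KS}, the existence of a quadruple point in every eversion \cite{MB} and the Li--Yau inequality \cite{LY}. M\"ader-Baumdicker and Seidel \cite{MBS} glued Willmore flows to prove that there are four classes for $8\pi<\omega\le12\pi$. They ask for the classes when $12\pi<\omega\le16\pi$. They also raise the problem for all $\omega$, and explain why arguments with multiple points cannot reach beyond $16\pi$.

Our first result says that, at every level, the index is the only possible obstruction.

\begin{thm}[Fixed index]\label{thm:index}
Let $k\ge1$. Immersions of index $k$ with $W<E$ exist if and only if $E>4\pi k$. Any two of them are joined by a regular homotopy along which $W<E$.
\end{thm}

The flow \eqref{eq:flow} reduces the proof to nonnegative potentials. An inversion centred just outside the surface then splits off a round sphere at no cost, which allows an induction on $k$. Finally, the nondegeneracy of the closing condition turns paths of potentials into regular homotopies. The bound $4\pi k$ by itself is the Dirac eigenvalue estimate of B\"ar \cite{Baer} for $k=1$ and of Martynyuk \cite{Mart} in general. Our induction contains another proof of it.

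It remains to find the levels at which the index can change.

\begin{thm}[Classes up to $16\pi$]\label{thm:low}
For $12\pi<\omega<16\pi$, the set $I(\omega)$ has exactly six classes, distinguished by the index $k\in\{-2,\dots,3\}$. The set $I(16\pi)$ has exactly one class.
\end{thm}

The six classes are separated by the Pl\"ucker estimate of \cite{FLPP}. At $16\pi$ we need five junctions between them. The middle one, between the two round classes, is the one predicted by Kusner, see \cite{MBS}.

Above $16\pi$, connectedness is lost and regained infinitely often.

\begin{thm}[Classes beyond $16\pi$]\label{thm:high}
There are a constant $C$ and numbers
\[
0<\varepsilon_n\le\min\{4\pi,\,Cn^{-2}\},\qquad n\ge4,
\]
with the following property. For $4\pi n<\omega\le4\pi(n+1)$, the set $I(\omega)$ has at most three classes. It has exactly three if $\omega<4\pi n+\varepsilon_n$, and exactly one if $\omega>4\pi n+\varepsilon_n$.
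\end{thm}

The upper bounds come from potentials with a double eigenvalue, and positivity comes from a blow-up argument. The numbers $\varepsilon_n$ have the variational description \eqref{eq:beta}. We do not compute them, nor do we decide the count at $\omega=4\pi n+\varepsilon_n$ itself.

In geometric terms, an immersed sphere of large energy $W$ can always be made round while its energy rises by at most $O(W^{-2})$. On the other hand, there are spheres of arbitrarily large energy for which some rise is necessary.

Section \ref{sec:prelim} collects facts about spinors, eigenvalues and inversions. Section \ref{sec:lift} treats the closing condition. Theorem \ref{thm:index} is proved in Section \ref{sec:fixed}, and Theorems \ref{thm:low} and \ref{thm:high} in Sections \ref{sec:low} and \ref{sec:high}. Two lemmas on concentrating potentials are deferred to Appendix \ref{app}.

\section{Preliminaries}\label{sec:prelim}

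\subsection{Spinors and potentials}

We identify $\RR^3$ with $\operatorname{Im}\HH$. In a conformal coordinate $z=x+\qi y$, a spinor is an $\HH$-valued function $\psi=\psi_1+\qj\psi_2$ with $\psi_1,\psi_2$ complex, and a potential is a real function. Pulling back by a holomorphic map $w$ multiplies them from the left by $\sqrt{w'}$ and $|w'|$, respectively. Put
\[
D=-\qj\,\partial_x+\qk\,\partial_y,\qquad \alpha=-\qk\,dz,\qquad\text{so that}\quad \alpha\wedge d\psi=-D\psi\,dx\wedge dy .
\]
The equation $D\psi=U\psi$ is independent of the coordinate and reads
\begin{equation}\label{eq:dirac}
2\partial\psi_2=U\psi_1,\qquad 2\bar\partial\psi_1=-U\psi_2 .
\end{equation}
Its solutions on $S^2$ form a right $\HH$-vector space $K(U)$. Dimensions and multiplicities of eigenspaces are taken over $\HH$. For bounded $U$, nontrivial solutions on connected open sets have isolated zeros, by the Carleman similarity principle \cite{FHS}.

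When no coordinate is in use, we refer everything to the round metric. In a stereographic coordinate this means dividing $U,\psi,D\psi$ by $B,B^{1/2},B^{3/2}$, where
\[
B=B_1,\qquad B_t(z)=\frac{2t}{t^2+|z|^2}.
\]
Then $D$ is self-adjoint, with eigenvalues $\pm m$ of multiplicity $m$ for $m\ge1$. The round sphere has potential $B$, that is, the constant $1$. Nontrivial elements of $K(B)$ have no zeros. We write $\langle a,b\rangle=\operatorname{Re}(\bar ab)$, and $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^2$ product and norm. The inverse $G=D^{-1}$ maps $L^{4/3}$ to $L^4$. In the stereographic coordinate it is convolution with
\[
G(z)=\frac{\qj z}{2\pi|z|^2}.
\]

We recall the Weierstrass representation \cite{KPP,Tai98}. For $\psi,\phi\in K(U)$, the form $\bar\psi\alpha\phi$ is globally defined and closed. Hence
\begin{equation}\label{eq:weier}
df=\bar\psi\,\alpha\,\psi
\end{equation}
defines $f\colon S^2\to\RR^3$ up to translation. Where $\psi\ne0$, this is a conformal immersion with $e^u=|\psi|^2$, normal $\nu=-\psi^{-1}\qi\psi$ and $\Delta f=-2U|\psi|^2\nu$. Thus its potential is $U$. Every conformal immersion arises in this way.

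By uniformization, any immersion becomes conformal after an orientation-preserving reparametrization. This can be chosen so that $U\in C^0$ depends continuously on $f\in C^2$. Such reparametrizations form a connected group \cite{SmaleDiff}, so they do not affect the classes.

\subsection{Eigenvalues}

We use standard perturbation theory \cite{Kato}. Each $\lambda_k$ is continuous on $L^\infty$, and $\lambda_k(U+c)=\lambda_k(U)-c$ for constants $c$. The eigenvalues and eigenspinors of $D-U-tV$ form analytic branches. The slopes of the branches through $0$ at $t=0$ are the eigenvalues of $-q_V$, where
\[
q_V(\psi)=\int V|\psi|^2\,dA,\qquad\psi\in K(U).
\]
Consequently $\lambda_k(U+V)<\lambda_k(U)$ whenever $V\ge0$ and $V\ne0$.

Along a continuous path on which $\dim K(U)$ is constant, so is $\ind U$. In particular, the indices of an immersion do not depend on the conformal parametrization. The maps $\psi\mapsto\psi_1-\qj\psi_2$ and $\psi_l(z)\mapsto\overline{\psi_l(\bar z)}$ show that $\lambda_k(-U)=-\lambda_{1-k}(U)$ and that reflecting $U$ preserves all $\lambda_k$. This gives the rule for reversing the orientation.

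The Pl\"ucker estimate \cite{FLPP}, for genus $0$ and degree $-1$, states that
\begin{equation}\label{eq:pluecker}
\|U\|^2\ge4\pi\,(\dim K(U))^2\qquad\text{for all smooth }U.
\end{equation}

Let $L^2_+$ be the set of nonnegative potentials in $L^2$. For $U\in L^2_+$ consider the compact self-adjoint operator
\[
T(U)=U^{1/2}GU^{1/2},
\]
with positive eigenvalues $\mu_1(U)\ge\mu_2(U)\ge\dots$, continued by zeros if necessary. We set $\mu_0=\infty$. By H\"older's inequality, $T$ and $\mu_k$, $k\ge1$, are uniformly continuous on bounded subsets of $L^2_+$. The $\mu_k$ are conformally invariant and homogeneous of degree one, with $\mu_1(B)=1$ and $\mu_2(B)=\frac12$. For bounded $U\ge0$ and $k\ge1$ we have the Birman--Schwinger principle
\begin{equation}\label{eq:BS}
\lambda_k(U)\text{ and }1-\mu_k(U)\text{ have the same sign.}
\end{equation}
Indeed, for $U\neq0$ each $\lambda_j(tU)$ decreases strictly in $t$, and $\dim K(tU)$ is the multiplicity of $1/t$ for $T(U)$. If $\lambda_0(U_0)<0<\lambda_1(U_0)$, the same argument relates $\lambda_k(U_0+U)$ to the $k$-th eigenvalue of $U^{1/2}(D-U_0)^{-1}U^{1/2}$.

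\subsection{Inversions}

Inversions act on spinors by the Moutard transformation \cite{Tai15}. We need the following consequences.

\begin{lem}\label{lem:inv}
Let $U$ be smooth, let $0\ne\psi\in K(U)$, and let $f$ be given by \eqref{eq:weier}. For $p\notin f(S^2)$ put $F=f-p$ and
\begin{equation}\label{eq:Up}
U_p=U-2\,\frac{\langle F,\nu\rangle}{|F|^2}\,|\psi|^2 .
\end{equation}
\begin{enumerate}[(i)]
\item The potential $U_p$ is smooth, $\|U_p\|=\|U\|$, and $\psi F^{-1}\in K(U_p)$ represents $F^{-1}$. If $p$ lies in the unbounded component of $\RR^3\setminus f(S^2)$, then $\ind U_p=\ind U$.
\item Suppose $|\psi(0)|=1$ in a coordinate $z$, and let $p=f(0)+t\nu(0)\notin f(S^2)$ with $|t|\le1$. Then $U_p-B_t$ is bounded near $z=0$, uniformly in $t$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Smoothness holds because $|\psi|^2\nu=-\bar\psi\qi\psi$. Given $\phi\in K(U)$ and a primitive $g$ of $\bar\psi\alpha\phi$, let $\tilde\phi=\phi-\psi F^{-1}g$. Then $d(F^{-1}g)=F^{-1}\bar\psi\alpha\tilde\phi$. For imaginary $X$ we have $\alpha\wedge X\alpha=-2\langle X,\qi\rangle\,dx\wedge dy$. Taking $X=\psi F^{-1}\bar\psi$ gives $D\tilde\phi=U_p\tilde\phi$.

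The pairs $(\phi,g)$ form a space of dimension $\dim K(U)+1$, and $\tilde\phi=0$ only for multiples of $(\psi,F)$. Hence $\dim K(U_p)\ge\dim K(U)$. The pair $(0,-1)$ yields $\psi F^{-1}$, which represents $F^{-1}$. Inverting once more returns $\psi$ and $U$, so the dimensions agree. Since $U_p\to U$ as $p\to\infty$, the claim on indices follows.

The form $(H^2-K)\,dA_f=(U^2+\Delta\log|\psi|^2)\,dx\,dy$, with $K$ the Gauss curvature, is invariant under inversions. Thus $U_p^2-U^2=\Delta\log|F|^2$ away from the zeros of $\psi$, and everywhere by continuity. Integration gives $\|U_p\|=\|U\|$.

(ii) Insert the expansions $\langle F,\nu\rangle=-t+O(|z|^2)$, $|F|^2=(t^2+|z|^2)(1+O(|z|))$ and $|\psi|^2=1+O(|z|)$ into \eqref{eq:Up}.
\end{proof}

\section{The closing condition}\label{sec:lift}

A spinor may have zeros, and eigenvalues may cross. We show that neither prevents the passage from potentials to immersions. In this section, potentials belong to $W^{1,4}$, so that solutions belong to $W^{2,4}\subset C^1$.

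\subsection{Nondegeneracy}

The next lemma takes the place of the invertibility of the Gram matrix in \cite{DLR}. It is the classical argument excluding Bonnet pairs of spheres, cf.\ \cite{KPP}, with one puncture allowed.

\begin{lem}\label{lem:bonnet}
Let $\psi,\phi\in L^{3/2}(S^2)$ solve \eqref{eq:dirac} on $S^2\setminus\{x_0\}$, and suppose $|\psi|\equiv|\phi|$. Then $\phi=\psi a$ for a constant $a\in\HH$.
\end{lem}

\begin{proof}
We may assume $\psi\ne0$. Let $Q(\psi)=\psi_1\partial\bar\psi_2-\bar\psi_2\partial\psi_1$. From \eqref{eq:dirac} we get
\[
2\bar\partial Q(\psi)=|\psi|^2\partial U-U\partial|\psi|^2,\qquad \bar\psi_1\partial\psi_1+\psi_2\partial\bar\psi_2=\partial|\psi|^2 .
\]
So $(Q(\psi)-Q(\phi))\,dz^2$ is a holomorphic quadratic differential away from $x_0$. At distance $r$ from $x_0$, interior estimates bound the spinors by $Cr^{-4/3}$ and their gradients by $Cr^{-7/3}$. The pole therefore has order at most three. A nonzero quadratic differential on $S^2$ has at least four poles, counted with order, so $Q(\psi)=Q(\phi)$.

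By \eqref{eq:dirac} and the second identity above, $d\psi\,\psi^{-1}$ is determined by $U$, $|\psi|$ and $Q(\psi)$. Hence $\psi^{-1}\phi$ is constant on the connected set where $\psi\ne0$.
\end{proof}

\begin{lem}\label{lem:double}
Let $U$ be smooth with $\dim K(U)=2$.
\begin{enumerate}[(i)]
\item Every quaternionic Hermitian form on $K(U)$ equals $q_V$ for some smooth $V$.
\item If the elements of $K(U)$ have no common zero, those without zeros form an open, dense and connected subset.
\end{enumerate}
\end{lem}

\begin{proof}
If (i) fails, we diagonalize a nonzero Hermitian matrix orthogonal to all $q_V$. This gives a basis $\psi,\phi$ with $a|\psi|^2+b|\phi|^2\equiv0$ for real $(a,b)\ne0$, contrary to Lemma \ref{lem:bonnet}. In (ii), the spinors with a zero form a closed subset of $\RR^8$. It is the smooth image of a real vector bundle of rank four over $S^2$, and so has codimension at least two.
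\end{proof}

\subsection{From potentials to regular homotopies}

Let $\sP\subset W^{1,4}\times W^{2,4}$ be the set of pairs $(U,\psi)$ with $0\ne\psi\in K(U)$. Let $\sP^*$ be the open subset where $\psi$ has no zeros.

\begin{lem}\label{lem:manifold}
The set $\sP$ is a Banach manifold. The intersection of $\sP^*$ with any connected open subset of $\sP$ is dense in it and path-connected.
\end{lem}

\begin{proof}
For $b\in\operatorname{Im}\HH$ and $\psi\ne0$ put $\Phi(U,\psi,b)=(D-U)\psi-\psi b$. Since $\int\bar\psi(D-U)\psi$ is real, $\Phi^{-1}(0)=\sP\times\{0\}$. Fix $(U,\psi)\in\sP$ and $x_0\in S^2$. We claim that
\[
(V,\chi,b)\mapsto\big((D-U)\chi-V\psi-\psi b,\ \chi(x_0)\big)\in W^{1,4}\times\HH
\]
is onto. As $D-U$ is Fredholm, the range is closed and the kernel is complemented. Let $(\phi,q)$ annihilate the range. Varying $\chi$ gives $(D-U)\phi=-q\delta_{x_0}$, so $\phi\in L^{3/2}$ by elliptic regularity. Varying $V$ gives $\langle\phi,\psi\rangle\equiv0$. Lemma \ref{lem:bonnet}, applied to $\psi\pm\phi$, now shows that $\phi=\psi c$ with $c$ constant and imaginary. Varying $b$ gives $c=0$, and then $q=0$. This proves the claim.

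Thus $\sP$ is a manifold on which evaluation at any point is a submersion. By compactness of $S^2$, each point of $\sP$ has arbitrarily small convex charts in which a fixed space of $N<\infty$ directions suffices for all these submersions. Take a segment in such a chart and translate it by a small vector in that space. The triples (translation, segment parameter, zero of the spinor) form a $C^1$-manifold of dimension $N+1+2-4<N$. Hence almost every translate lies in $\sP^*$. As $\sP^*$ is open, its intersection with the chart is dense and path-connected. A chain of charts gives the statement.
\end{proof}

\begin{prop}\label{prop:lift}
Suppose the potentials of two immersions are joined by a path $(U_t)_{t\in[0,1]}$ in $W^{1,4}$ with $K(U_t)\ne0$ and $\|U_t\|^2<E$. Then the immersions are joined by a regular homotopy with $W<E$.
\end{prop}

\begin{proof}
The set $\{(t,\psi):\psi\in K(U_t),\ \|\psi\|=1\}$ is compact by elliptic estimates. Its fibres over $[0,1]$ are nonempty and connected, so it is connected. The two immersions therefore lie in one component of the open set $\sP\cap\{\|U\|^2<E\}$. Lemma \ref{lem:manifold} and \eqref{eq:weier} give a path of $C^2$-immersions with $W<E$ between them. These conditions are open in $C^2$, so the path can be smoothed with fixed endpoints.
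\end{proof}

\section{Connectedness at fixed index}\label{sec:fixed}

We compare the sets
\begin{align*}
Z_k(E)&=\{U\in W^{1,4}:\lambda_k(U)=0,\ \|U\|^2<E\},\\
O_k(E)&=\{U\in L^2_+:\mu_k(U)>1,\ \|U\|^2<E\}.
\end{align*}
The second is relatively open in the convex set $L^2_+$.

\subsection{Global existence and convergence of the flow}

\begin{lem}\label{lem:flow}
Let $k\ge1$ and $U\in Z_k(E)$. For $t\in[0,\infty]$ there is a unique $s(t)\in(0,1]$ such that $U(t)=s(t)U_+-e^{-t}U_-$ satisfies $\lambda_k(U(t))=0$. This is a continuous path in $Z_k(E)$ from $U$ to a nonnegative potential.
\end{lem}

\begin{proof}
Since $\lambda_k(-U_-)\ge\lambda_k(0)>0$, we have $U_+\ne0$. Hence $\lambda_k(sU_+-e^{-t}U_-)$ is strictly decreasing in $s$. It is positive at $s=0$ and nonpositive at $s=1$. So $s(t)$ exists and is unique, and therefore continuous. Finally, $|U(t)|\le|U|$.
\end{proof}

The function $s$ is nonincreasing, so the energy is as well. Wherever the eigenvalue is simple, differentiating the constraint shows that $U(t)$ solves \eqref{eq:flow}. Lemma \ref{lem:flow} continues this flow through eigenvalue crossings.

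\subsection{Splitting off a round sphere}

\begin{lem}\label{lem:good}
Let $k\ge1$ and let $e\in\RR^3$ be a unit vector. Every component of $O_k(E)$ contains an element $cU$, where $c>1$ and $U>0$ is the potential of a smooth immersion $f$ of index $k$ for which $\langle f,e\rangle$ has a unique maximum point.
\end{lem}

\begin{proof}
The component contains a smooth positive function. By \eqref{eq:BS} it can be written as $cU$ with $c>1$ and $\lambda_k(U)=0$. All changes of $U$ below are uniformly small.

If $\dim K(U)\ge2$, take $\HH$-independent $\psi,\phi\in K(U)$ of norm one. By Lemma \ref{lem:bonnet}, $V=|\psi|^2-|\phi|^2\ne0$, so $q_V(\psi)\ne q_V(\phi)$. For small $t>0$, the potential $U+tV+\lambda_k(U+tV)$ thus has index $k$ and a smaller kernel. Repeating this, we reach $\ind U=\{k\}$.

By Lemma \ref{lem:manifold} we may next assume that $U$ belongs to a $C^2$-immersion. We approximate it in $C^2$ by a smooth immersion with a unique highest point. The inequalities $\lambda_{k-1}<0<\lambda_{k+1}$ persist, so the index remains $k$.
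\end{proof}

\begin{prop}\label{prop:O}
For $k\ge0$, the set $O_k(E)$ is empty if $E\le4\pi k$. It is nonempty and path-connected if $E>4\pi k$.
\end{prop}

\begin{proof}
The case $k=0$ is clear by convexity. Let $k\ge1$ and assume the statement for $k-1$.

\textit{Step 1: Attaching a sphere.} By the inductive hypothesis,
\[
\mathcal A=\{(A,c)\in L^2_+\times(1,\infty):\mu_{k-1}(A)>1,\ \|A\|^2+4\pi c^2<E\}
\]
is empty for $E\le4\pi k$, and nonempty and connected otherwise. For $(A,c)\in\mathcal A$, Lemma \ref{lem:decouple} and $B_t\rightharpoonup0$ give
\[
\liminf_{t\searrow0}\mu_k(A+cB_t)\ge\min\{\mu_{k-1}(A),c\},\qquad \lim_{t\searrow0}\|A+cB_t\|^2=\|A\|^2+4\pi c^2 .
\]
Hence $A+cB_t$ lies in one component $\mathcal O(A,c)$ of $O_k(E)$ for all small $t$. By uniform continuity of $\mu_k$, this component is locally constant in $(A,c)$, and thus constant. It remains to show that every component has this form.

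\textit{Step 2: Detaching a sphere.} Take $cU$ and $f$ from Lemma \ref{lem:good} in a given component. After rotating $S^2$ and scaling $f$, the highest point is $z=0$ and $|\psi(0)|=1$ in the stereographic coordinate. Since $U>0$ and $\langle\Delta f(0),e\rangle\le0$, we have $\nu(0)=e$.

Let $U^t=U_p$ for $p=f(0)+te$ and $t>0$, and let $U^\infty=U$. By Lemma \ref{lem:inv}(i), $\lambda_k(U^t_+)\le\lambda_k(U^t)=0$. Therefore
\begin{equation}\label{eq:slack}
\mu_k(U^t_+)\ge1,\qquad\|U^t_+\|\le\|U\|,
\end{equation}
and $cU^t_+$ stays in the given component.

As $t\searrow0$, the functions $U^t-B_t$ converge pointwise away from $z=0$. They are uniformly bounded on $S^2$, by Lemma \ref{lem:inv}(ii) and because $f(0)$ has only one preimage. So they converge in $L^2$ to some $A_0$. Put $A=(A_0)_+$. Since $|(A_0+B_t)_+-A-B_t|\le\min\{|A_0|,B_t\}$, we obtain
\begin{equation}\label{eq:split}
\|U^t_+-A-B_t\|\to0 .
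\end{equation}
Now \eqref{eq:slack} gives $\|A\|^2+4\pi\le\|U\|^2$. Together with Lemma \ref{lem:decouple} and $\mu_2(B)<1$, it also gives $\mu_{k-1}(A)\ge1$. Thus $(cA,c)\in\mathcal A$. By \eqref{eq:slack} and \eqref{eq:split}, the segment from $cU^t_+$ to $cA+cB_t$ lies in $O_k(E)$ for small $t$. The given component is therefore $\mathcal O(cA,c)$.
\end{proof}

By homogeneity, \eqref{eq:BS} and monotonicity, it follows that for $k\ge1$
\begin{equation}\label{eq:bound}
\begin{aligned}
\|U\|^2&\ge4\pi k\,\mu_k(U)^2&&\text{for }U\in L^2_+,\\
\|U_+\|^2&\ge4\pi k&&\text{for }U\in L^\infty\text{ with }\lambda_k(U)\le0 .
\end{aligned}
\end{equation}

\subsection{Proof of Theorem \ref{thm:index}}\label{sec:proof1}

\begin{proof}[Proof of Theorem \ref{thm:index}]
The existence statement follows from Proposition \ref{prop:O}, Lemma \ref{lem:good} and \eqref{eq:bound}. By Proposition \ref{prop:lift}, it remains to show that $Z_k(E)$ is path-connected. By Lemma \ref{lem:flow} it suffices to join two nonnegative elements.

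Multiplied by a constant slightly larger than one, both lie in $O_k(E)$. By Proposition \ref{prop:O} and openness, they are joined there by a polygonal path $U_t$ with smooth intermediate vertices. Then $U_t/\mu_k(U_t)$ is the required path in $Z_k(E)$.
\end{proof}

\section{The classes up to $16\pi$}\label{sec:low}

\subsection{Thresholds}

For $k\in\ZZ$ and $n\ge4$ define
\begin{equation}\label{eq:beta}
\begin{aligned}
\beta_k&=\inf\{\|U\|^2:U\text{ smooth},\ \lambda_{k-1}(U)=\lambda_k(U)=0\},\\
\varepsilon_n&=\beta_n-4\pi n .
\end{aligned}
\end{equation}
Then $\beta_k=\beta_{2-k}$, and $\beta_k\ge16\pi$ by \eqref{eq:pluecker}.

Let $4\pi n<\omega\le4\pi(n+1)$, now for any $n\ge1$. By Theorem \ref{thm:index} and reversal of orientation, immersions of index $k$ with $W<\omega$ exist exactly for $1-n\le k\le n$. For each such $k$ they lie in a single class $\sC_k$ of $I(\omega)$.

\begin{lem}\label{lem:count}
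Every class of $I(\omega)$ is one of $\sC_{1-n},\dots,\sC_n$. If $\omega>\beta_k$, then $\sC_{k-1}=\sC_k$. If $\omega<\beta_k$, no path in $I(\omega)$ joins an immersion with an index $<k$ to one with an index $\ge k$.
\end{lem}

\begin{proof}
Every immersed Willmore sphere other than the round one has a negative second variation \cite{HMB}. So the energy of any immersion with $W=\omega$ can be lowered, to first or to second order. This proves the first claim.

If $\omega>\beta_k$, the sets $Z_{k-1}(\omega)$ and $Z_k(\omega)$ intersect. Both are path-connected, by Section \ref{sec:proof1} and the symmetry $U\mapsto-U$. Proposition \ref{prop:lift} gives the second claim.

Along a path as in the third claim, the closed sets $\{t:\lambda_{k-1}\ge0\}$ and $\{t:\lambda_k\le0\}$ are nonempty. They cover the interval by \eqref{eq:closing}, so they intersect. At a common point, $W\ge\beta_k$.
\end{proof}

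\subsection{The junctions at $16\pi$}

\begin{lem}\label{lem:junction}
Let $f$ be an immersion whose potential $U$ changes sign and satisfies $\ind U=\{k-1,k\}$. For each $l\in\{k-1,k\}$, there is a path in $I(W(f))$ from $f$ to an immersion of index $l$ and smaller energy.
\end{lem}

\begin{proof}
The forms $q_{U_+}$ and $q_{U_-}$ are positive definite on $K(U)$. Choose $s>0$ so that, for $V=U_--sU_+$, the form $q_V$ is singular and semidefinite. We take it nonnegative if $l=k$ and nonpositive if $l=k-1$. In both cases $(U,V)<0$. By Lemma \ref{lem:double}, a small change makes $V$ smooth and $q_V$ of rank one, with the same sign and with a null vector $\psi$ that has no zeros.

For small $t\ge0$ we then have $\lambda_l(U+tV)=O(t^2)$, with an analytic branch of eigenspinors starting at $\psi$. This yields a path of immersions of index $l$, with potentials $U+tV+\lambda_l(U+tV)$ and energies $\|U\|^2+2t(U,V)+O(t^2)$. By Lemma \ref{lem:double}(ii), its initial point is joined to $f$ at constant energy.
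\end{proof}

\begin{prop}\label{prop:examples}
For $k=1,2,3$ there is an immersion as in Lemma \ref{lem:junction} with $W=16\pi$.
\end{prop}

\begin{proof}
By \eqref{eq:pluecker}, there are at most two indices at this energy.

\textit{Step 1: $k=1$.} Kusner's Morin surface \cite{Kusner} is an immersed sphere with $W=16\pi$ which a rotation maps to itself with the opposite orientation. Its set of indices is a nonempty interval invariant under $k\mapsto1-k$, so it is $\{0,1\}$. By monotonicity of the eigenvalues, $U$ takes both signs.

\textit{Step 2: Radial potentials.} Let $r=|z|$ and $\varrho=r^2$. For radial $U$, the operator $D-U$ splits into modes $m\ge0$, spanned over $\HH$ by the spinors $z^ma(\varrho)+\qj z^{m+1}b(\varrho)$ with $a,b$ real. Equation \eqref{eq:dirac} becomes
\begin{equation}\label{eq:radial}
-2a'=Ub,\qquad 2(m+1)b+2\varrho b'=Ua .
\end{equation}
The corresponding $f$ is a surface of revolution whose parallels are traversed $2m+1$ times. The inclination angle $\theta=2\arg(a+\qi rb)$ of its profile, with $\theta(0)=0$, satisfies
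\[
2U=\partial_r\theta+(2m+1)\frac{\sin\theta}{r}.
\]
For a spinor regular at infinity, $\theta(\infty)$ is an odd multiple of $\pi$. Integrating $rU^2\ge(2m+1)\sin\theta\,\partial_r\theta$ until $|\theta|=\pi$ gives
\begin{equation}\label{eq:mode}
\|U\|^2\ge4\pi(2m+1).
\end{equation}
By Sturm oscillation theory, the eigenvalues within one mode are simple and are distinguished by $\theta(\infty)$, which is constant under deformation. The first positive eigenvalue of $D$ in mode $m$ is $m+1$. It has $a=b=(1+\varrho)^{-m-1}$ and $\theta(\infty)=\pi$.

\textit{Step 3: $k=2$.} We use a two-soliton potential, cf.\ \cite{SY}. In the coordinate $z$, let
\[
U=\frac{4(-1+3\varrho+3\varrho^2-\varrho^3)}{d},\qquad d=(1+\varrho)^4-12\varrho^2>0 .
\]
It is smooth on $S^2$ and changes sign. One checks that $U^2=4(\varrho d'/d)'$, so $\|U\|^2=16\pi$. Substitution shows that \eqref{eq:radial} has the regular solutions
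\begin{align*}
(a,b)&=d^{-1}\,(1+3\varrho^2-2\varrho^3,\ -2+3\varrho+\varrho^3)&&\text{for }m=0,\\
(a,b)&=d^{-1}\,(1+2\varrho-\varrho^2,\ -1+2\varrho+\varrho^2)&&\text{for }m=1 .
\end{align*}
In both cases $a>0$ on $[0,1]$ and $b>0$ on $[1,\infty)$, so $\theta(\infty)=\pi$. Along $tU$, $0\le t\le1$, the first positive eigenvalue in each of the modes $0$ and $1$ therefore ends at zero. By \eqref{eq:mode}, no eigenvalue of a mode $m\ge2$ meets zero. Hence $\ind U=\{1,2\}$. The spinor with $m=0$ has no zeros on $S^2$ and gives the immersion.

\textit{Step 4: $k=3$.} The constant $U=2$ on $S^2$ has energy $16\pi$ and indices $\{2,3\}$. We create a change of sign by inversion. The spinor of mode $1$ can be normalized so that $|\psi|^2=\sin^2\vartheta$, where $\vartheta$ is the polar angle. The parallels of $f$ are threefold circles of length $2\pi\sin^3\vartheta$, so $f$ lies in a solid cylinder of radius $\frac13$.

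At a point $x_0$ of the equator, $H=2$. By \eqref{eq:Up}, $U_p(x_0)<0$ if $p$ lies in the open ball of radius $\frac12$ about $f(x_0)-\frac12\nu(x_0)$. Choose such a $p$ outside the cylinder. By rotational invariance, the elements of $K(2)$ have no common zero. So we may replace $\psi$ by a nearby spinor without zeros, keeping $U_p(x_0)<0$ and keeping $p$ in the unbounded component. By Lemma \ref{lem:inv}, the inverted immersion has energy $16\pi$ and indices $\{2,3\}$. In particular, $U_p$ also takes positive values.
\end{proof}

\subsection{Proof of Theorem \ref{thm:low}}

\begin{proof}[Proof of Theorem \ref{thm:low}]
Here $n=3$. If $\omega<16\pi$, then $\omega<\beta_k$ for all $k$. By Lemma \ref{lem:count}, the classes $\sC_{-2},\dots,\sC_3$ are distinct, there are no others, and the index is constant on each. If $\omega=16\pi$, Lemma \ref{lem:junction} and Proposition \ref{prop:examples} give $\sC_0=\sC_1=\sC_2=\sC_3$. Reversing the orientation gives $\sC_{-2}=\sC_{-1}=\sC_0$.
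\end{proof}

\section{The classes beyond $16\pi$}\label{sec:high}

We now know that $\beta_1=\beta_2=\beta_3=16\pi$, and we estimate the remaining thresholds.

\subsection{Upper bounds}

\begin{prop}\label{prop:up1}
For $k\ge4$ we have $\beta_k\le4\pi(k+1)$.
\end{prop}

\begin{proof}
Let $0<\delta<4\pi$ and choose a smooth $R\in O_{k-3}(4\pi(k-3)+\delta)$. Then $\mu_{k-2}(R)<1$ by \eqref{eq:bound}. Let $R_t(z)=t^{-1}R(z/t)$.

The leading eigenvalues of $T(2)=2G$ are $2,1,1,\frac23$. By Lemma \ref{lem:double}(i), there is a space of smooth functions $Y$ which $Y\mapsto q_Y$ maps isomorphically onto the Hermitian forms on $K(2)$. For $Y$ in a small closed ball of this space, restrict $T(2+Y)$ to its spectral subspace near $1$. Projecting and orthonormalizing a fixed basis of $K(2)$ represents this restriction by a Hermitian matrix $M_0(Y)=\mathrm{Id}+\frac12q_Y+o(|Y|)$.

By Lemma \ref{lem:decouple}, the same construction applies to $T(2+Y+R_t)$ for small $t$. It gives matrices $M_t(Y)$, continuous in $Y$, which converge uniformly to $M_0(Y)$ as $t\searrow0$. Exactly $1+(k-3)$ eigenvalues lie above those of $M_t(Y)$. By the Brouwer degree, $M_t(Y)=\mathrm{Id}$ for some $Y$ in the ball. Then $2+Y+R_t$ has the indices $k-1$ and $k$. Its energy is arbitrarily close to $16\pi+\|R\|^2$ if the ball and $t$ are small. Let $\delta\to0$.
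\end{proof}

A ring of $n$ small spheres does better, because its spectrum is already close to a crossing.

\begin{prop}\label{prop:up2}
For large $n$ we have $\beta_n\le4\pi n+Cn^{-2}$.
\end{prop}

\begin{proof}
We work in the coordinate $z$. Fix a smooth radial $Y\ge0$, supported in $\{|z|\le\frac12\}$, with
\begin{equation}\label{eq:Y}
\int Y(1-|z|^2)\,dx\,dy>4\pi .
\end{equation}
Let $0\le s\le1/n$. For large $n$ we have $\lambda_0(sY)<0<\lambda_1(sY)$ and
\[
(D-sY)^{-1}=G+s\,GY^{1/2}(1-sT(Y))^{-1}Y^{1/2}G .
\]
The last term has a smooth kernel near the unit circle.

\textit{Step 1: A matrix model.} Let $z_l=e^{2\pi\qi l/n}$. For $v\in\HH^n$ put $\psi_v=\sum_lG(\cdot-z_l)v_l$, and define a Hermitian matrix $M(s)$ by
\[
\langle v,M(s)v\rangle=\sum_{l\ne l'}\langle v_l,G(z_l-z_{l'})v_{l'}\rangle+s\big(Y^{1/2}\psi_v,(1-sT(Y))^{-1}Y^{1/2}\psi_v\big).
\]
By the rotational symmetry of order $n$, it preserves the complex planes
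\[
X_m=\{v_l=z_l^ma+\qj z_l^{m+1}b:a,b\in\CC\},\qquad0\le m\le n-1 .
\]
The space $X_0\oplus X_{n-1}$ is a quaternionic isotypic component of this symmetry. We have
\[
\sum_{l=1}^{n-1}\frac{z_l^{m+1}}{1-z_l}=m-\frac{n-1}2,\qquad\sum_{l=1}^n\frac{z_l^{m+1}}{z-z_l}=\frac{nz^m}{z^n-1}.
\]
Hence $M(0)$ acts on $X_m$ by $(a,b)\mapsto\frac{n-1-2m}{4\pi}(b,a)$, and for $v\in X_m$
\[
|\psi_v|^2=\frac{n^2}{4\pi^2}\,\frac{|b|^2|z|^{2m}+|a|^2|z|^{2(n-1-m)}}{|z^n-1|^2}.
\]
So the least eigenvalue of $M(0)$ occurs only on $X_0\oplus X_{n-1}$. For $m\in\{0,1\}$, the least eigenvalue of $M(1/n)$ on $X_m$ is
\[
-\frac{n-1-2m}{4\pi}+\frac1{8\pi^2}\int Y|z|^{2m}\,dx\,dy+o(1)\qquad\text{as }n\to\infty .
\]
By \eqref{eq:Y}, for large $n$ it is smaller on $X_1$ than on $X_0\oplus X_{n-1}$. Fix such an $n$.

\textit{Step 2: Realization by potentials.} Approximate $B$ in $L^2$ by a smooth radial $A\ge0$ with compact support in $\CC$ and $\mu_1(A)=1>\mu_2(A)$. By continuity, $K(A)$ is spanned by a spinor $\psi$ of mode $0$. Outside a large disc it is a nonzero multiple of $G(z)$. As $\psi=G(A\psi)$, this means that $\int A\psi\ne0$.

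Let $R=\sum_lt^{-1}A((\cdot-z_l)/t)$. After rescaling about each $z_l$, the operator $R^{1/2}(D-sY)^{-1}R^{1/2}$ becomes
\[
\bigoplus_{l=1}^nT(A)+t\,\iota^*M(s)\iota+O(t^2),\qquad(\iota\phi)_l=\int A^{1/2}\phi_l .
\]
On the top eigenspace of the first term, $\iota$ is a nonzero multiple of an equivariant isometry. The $n$ largest eigenvalues are therefore $1+t\kappa\sigma+O(t^2)$, where $\kappa>0$ is fixed and $\sigma$ runs through the eigenvalues of $M(s)$, with matching symmetry types.

Fix a small $t$. Among these $n$ eigenvalues, compare the least one of type $X_0\oplus X_{n-1}$ with the least one of all other types. Both are continuous in $s$, and by Step 1 their order is reversed between $s=0$ and $s=1/n$. For some $s$ they thus have a common value $\tau=1+O(t)$. By the Birman--Schwinger principle, $sY+R/\tau$ has the indices $n-1$ and $n$. Letting $t\to0$ and then $A\to B$ gives $\beta_n\le4\pi n+\|Y\|^2n^{-2}$.
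\end{proof}

\subsection{The lower bound}

At an almost minimal potential of index $k$, zero is the highest of the small eigenvalues. In a blow-up limit this makes a certain matrix semidefinite, and a commutator identity then excludes zeros of the spinor.

\begin{lem}\label{lem:matrix}
Let $z_l=x_l+\qi y_l$ be finitely many distinct points. Let $M\ge0$ be a quaternionic Hermitian matrix with $M_{lm}=G(z_l-z_m)$ for $l\ne m$. If $Mv=0$ and $\sum_lv_l=0$, then $v=0$.
\end{lem}

\begin{proof}
For real $h=(h_l)$ write $hv=(h_lv_l)$. Since $Mv=0$,
\begin{align*}
(M(hv))_l&=\sum_{m\ne l}(h_m-h_l)M_{lm}v_m,\\
\langle hv,M(hv)\rangle&=-\frac12\sum_{l\ne m}(h_l-h_m)^2\langle v_l,M_{lm}v_m\rangle .
\end{align*}
The sum of the second expression for $h=x$ and $h=y$ is
\[
-\frac1{4\pi}\sum_{l,m}\langle v_l,\qj(z_l-z_m)v_m\rangle=0,
\]
because $\sum v_l=0$. As $M\ge0$, we get $M(xv)=M(yv)=0$. Consequently
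\[
0=\qj(M(xv))_l-\qk(M(yv))_l=\frac1{2\pi}\sum_{m\ne l}v_m=-\frac{v_l}{2\pi}.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:lower}
For $k\ge1$ we have $\beta_k>4\pi k$.
\end{prop}

\begin{proof}
Call a sequence of smooth potentials $U_i$ \emph{$k$-critical} if $\lambda_k(U_i)=0$, $\|U_i\|^2\to4\pi k$, and each $K(U_i)$ contains a spinor $\psi_i\ne0$ with a zero. A kernel of dimension at least two always contains such a spinor. By \eqref{eq:bound}, it suffices to exclude critical sequences.

Suppose there is one, and take $k$ minimal. We place the zeros at $z=\infty$. We pass to subsequences freely, and note that conformal reparametrizations preserve criticality.

\textit{Step 1: Limits of the spinors.} Let $V$, $S$ and $j$ be given by Lemma \ref{lem:compact}, and let $\tau$ be the limit of $\tau_i=U_i^2\,dA$. Scale $\psi_i$ so that $u_i=\log|\psi_i|^2$ has mean zero. By the Gauss equation and $K\le H^2$,
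\[
\sigma_i=(\Delta u_i-1+U_i^2)\,dA,
\]
taken in the sense of distributions, is a nonnegative measure. It has an atom of mass at least $4\pi$ at each zero, and $(\sigma_i-\tau_i)(S^2)=-4\pi$. Both measures transform by pull-back under conformal maps. Let $\sigma_i\rightharpoonup\sigma$ and
\[
o(z)=\frac1{4\pi}(\sigma-\tau)(\{z\}).
\]

We have $u_i=\Gamma*(\tau_i-\sigma_i)\le\Gamma*\tau_i+C$, where $\Gamma$ is the Green function of $-\Delta$. As $\tau$ has no atoms outside $S$, the Brezis--Merle estimate \cite{BM} bounds $e^{u_i}$ in $L^p_{\mathrm{loc}}(S^2\setminus S)$ for every $p<\infty$. So $\psi_i$ is bounded in $W^{1,3/2}_{\mathrm{loc}}$ and converges in $L^4_{\mathrm{loc}}(S^2\setminus S)$ to a solution of $D\psi=V\psi$. Since $u_i\to\Gamma*(\tau-\sigma)$ in $L^1$, we have $|\psi|^2=\exp(\Gamma*(\tau-\sigma))$. In particular $\psi\ne0$, and near every $z\in S^2$
\begin{equation}\label{eq:order}
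|\psi|\le C\operatorname{dist}(\cdot,z)^{o(z)}.
\end{equation}

\textit{Step 2: Choice of scale.} We claim that, after affine changes of $z$,
\begin{equation}\label{eq:frame}
o(\infty)\ge1,\qquad o(z)>-2\quad\text{for all }z\in\CC .
\end{equation}
Start with $\Omega_i=\CC$ and $N=k$, which satisfy
\begin{equation}\label{eq:cluster}
\tau_i(\Omega_i)\to4\pi N,\qquad\liminf\,(\sigma_i-\tau_i)(S^2\setminus\Omega_i)\ge4\pi .
\end{equation}
Take a smallest closed disc carrying mass $4\pi N-\pi$ of $\tau_i|_{\Omega_i}$, map it to the unit disc, and apply Step 1. The complements of $\Omega_i$ shrink to $\infty$, so
\[
4\pi(k-N)\le\tau(\{\infty\})\le4\pi(k-N)+\pi .
\]
Atoms of $\tau$ are multiples of $4\pi$, so the left inequality is an equality. By \eqref{eq:cluster}, $o(\infty)\ge1$. By minimality of the disc, all atoms in $\CC$ have mass less than $4\pi N$.

Suppose $o(z)\le-2$ for some $z\in\CC$. Then $\tau(\{z\})=4\pi N'$ with $1\le N'<N$, and $(\sigma-\tau)(S^2\setminus\{z\})\ge4\pi$. Let $r_i\to0$ so slowly that the discs about $z$ of radii $r_i$ and $r_i^2$ capture, in the limit, exactly the atoms of $\tau$ and $\sigma$ at $z$. The larger discs satisfy \eqref{eq:cluster} with $N'$. The smaller ones ensure that their complements shrink to $\infty$ after the next rescaling. We can therefore repeat the construction. Since $N$ decreases, we arrive at \eqref{eq:frame}.

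By \eqref{eq:order}, $\psi$ is now integrable and vanishes at $\infty$. Let $z_l$ be the points of $S\cap\CC$. Cutting off near $S$ shows that the distribution $(D-V)\psi$ annihilates all test spinors vanishing at the $z_l$. Hence
\begin{equation}\label{eq:poles}
(D-V)\psi=\sum_lv_l\delta_{z_l}\qquad\text{with }v_l\in\HH .
\end{equation}

\textit{Step 3: A one-sided estimate.} Fix $\delta>0$ with $(\|U_i\|+\delta)^2<4\pi(k+1)$ for large $i$. Let $Y>0$ be continuous with $\|Y\|=1$. By monotonicity and \eqref{eq:bound},
\[
\lambda_k(U_i+sY)<0<\lambda_{k+1}(U_i+sY)\qquad\text{for }0<s<\delta .
\]
Thus $Y^{-1}(D-U_i)$, which is self-adjoint on $L^2(Y\,dA)$, has no spectrum in $(0,\delta)$. For smooth $\chi$ this gives $\delta((D-U_i)\chi,\chi)\le\int Y^{-1}|(D-U_i)\chi|^2\,dA$. Letting $Y$ approach a multiple of $|(D-U_i)\chi|^{2/3}$, we find
\begin{equation}\label{eq:onesided}
\delta\,((D-U_i)\chi,\chi)\le\|(D-U_i)\chi\|_{L^{4/3}}^2 .
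\end{equation}

Choose real cut-off functions $\eta_l$ with disjoint compact supports in $\CC$, equal to one near $z_l$. Put $\xi_l=(D\eta_l)\psi$ and $\xi=\sum\xi_lh_l$, where $h_l\in\HH$. Insert $\chi=\sum\eta_l\psi_ih_l+\zeta$ into \eqref{eq:onesided}, with $\zeta$ smooth and supported away from $S$. The terms quadratic in $\psi_i$ on the left vanish pointwise, because $D\eta_l$ is imaginary. In the limit,
\begin{equation}\label{eq:limit}
2(\xi,\zeta)+((D-V)\zeta,\zeta)\le\delta^{-1}\|\xi+(D-V)\zeta\|_{L^{4/3}}^2 .
\end{equation}
Points have zero $W^{1,4/3}$-capacity, so this holds for all smooth $\zeta$.

\textit{Step 4: The limit $V$ is not zero.} Suppose $V=0$. In the coordinate $z$ we then have $\psi=\sum G(\cdot-z_l)v_l$, and the zero at infinity means that $\sum v_l=0$. Discard the points with $v_l=0$. Some remain, since $\psi\ne0$. Taking $\zeta=-G\xi$ in \eqref{eq:limit} gives $(\xi,G\xi)\ge0$.

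Write $w_l=v_lh_l$. From $D(\eta_l\psi)=\xi_l+v_l\delta_{z_l}$ we obtain $G\xi_l=\eta_l\psi-G(\cdot-z_l)v_l$. Testing the same identity with $G(\cdot-z_m)w_m$ gives
\[
(\xi_lh_l,G\xi_mh_m)=\langle w_l,G(z_l-z_m)w_m\rangle\qquad\text{for }l\ne m .
\]
The diagonal terms are real multiples of $|w_l|^2$. Hence $(\xi,G\xi)=\langle w,Mw\rangle$ for a matrix $M\ge0$ as in Lemma \ref{lem:matrix}. If all $h_l=1$, then $G\xi=(\sum\eta_l-1)\psi$ is pointwise orthogonal to $\xi$. Therefore $Mv=0$, and the lemma gives $v=0$, a contradiction.

\textit{Step 5: Compactness.} By Step 4, $j\ge1$ and there is $0\ne\zeta\in K(V)$. Inserting its real multiples into \eqref{eq:limit} gives $(\xi,\zeta)=0$. By \eqref{eq:poles}, this means that $\langle v_lh_l,\zeta(z_l)\rangle=0$ for all $l$ and $h_l$. So either $\zeta$ has a zero, or all $v_l$ vanish and $\psi\in K(V)$. In both cases, the constant sequence $V$ is $j$-critical. By minimality, $j=k$ and $S=\emptyset$.

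We have shown that every $k$-critical sequence, after conformal reparametrizations, subconverges in $L^2$ to a potential $V\ge0$ which is itself $k$-critical.

\textit{Step 6: Conclusion.} Take such a $V$, a nontrivial spinor in $K(V)$ with a zero, and its map $f$. Let $\Omega$ be the unbounded component of $\RR^3\setminus f(S^2)$. Its boundary is infinite, as $f$ is not constant, while the spinor has finitely many zeros. Hence some point of $\Omega$ has a nearest point $f(x_0)$ at which the spinor does not vanish. Let $p_i\to f(x_0)$ along the segment between them, which is normal to $f$.

By Lemma \ref{lem:inv}(i), the sequence $V_{p_i}$ is $k$-critical. Let $V'$ be its limit from Step 5. Because that convergence is strong, any weak limit of other conformal reparametrizations of $V_{p_i}$ is zero or a conformal image of $V'$. By Lemma \ref{lem:inv}(ii), one such limit is $\pm B$. So $V'$ is a conformal image of $B$, and nontrivial elements of $K(V')$ have no zeros. This contradicts the criticality of $V'$.
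\end{proof}

\subsection{Proof of Theorem \ref{thm:high}}

\begin{proof}[Proof of Theorem \ref{thm:high}]
The bounds for $\varepsilon_n$ follow from Propositions \ref{prop:up1}, \ref{prop:up2} and \ref{prop:lower}. Let $n\ge4$ and $4\pi n<\omega\le4\pi(n+1)$. By Propositions \ref{prop:examples} and \ref{prop:up1},
\[
\beta_{2-k}=\beta_k\le4\pi n<\omega\qquad\text{for }1\le k\le n-1 .
\]
Lemma \ref{lem:count} gives $\sC_{2-n}=\dots=\sC_{n-1}$, so every class is one of $\sC_{1-n},\sC_1,\sC_n$. By the same lemma, these three are distinct if $\omega<\beta_n$ and coincide if $\omega>\beta_n$.
\end{proof}

\begin{rem}
Let $f$ have index $n\ge3$ and $W(f)<\beta_n$. Throughout its class in $I(W(f))$ we have $4\pi n\le W<4\pi(n+1)$. Willmore spheres have energy in $4\pi\NN$ \cite{Bryant}, so one in this class would be a local minimizer, which \cite{HMB} excludes. The Willmore flow starting at $f$ therefore cannot converge smoothly to a Willmore sphere. Its singularity is unavoidable in the sense of \cite{MBS}.
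\end{rem}

\appendix

\section{Concentrating potentials}\label{app}

All norms in this appendix refer to the round metric.

\begin{lem}[Decoupling]\label{lem:decouple}
Let $A_i,R_i$ be bounded sequences in $L^2_+$ with $\|R_i\|_{L^1}\to0$. Assume that the $A_i^2$ are equi-integrable, or that the supports of $A_i$ and $R_i$ stay a fixed positive distance apart. Then, in operator norm,
\[
T(A_i+R_i)=T_i'+T_i''+o(1),\qquad T_i'=T(A_i)+o(1),\qquad T_i''=T(R_i)+o(1),
\]
where $T_i',T_i''$ are self-adjoint and act on orthogonal subspaces. In particular, $\mu_k(A_i+R_i)$ equals, up to $o(1)$, the $k$-th largest of the numbers $\mu_l(A_i),\mu_l(R_i)$, $l\ge1$.
\end{lem}

\begin{proof}
In the first case, the set $\{R_i>\|R_i\|_{L^1}^{1/2}\}$ has measure tending to zero. Restricting $R_i$ to this set and $A_i$ to its complement changes both by $o(1)$ in $L^2$. So in both cases we may assume $A_iR_i=0$, and it suffices to show that $A_i^{1/2}GR_i^{1/2}\to0$.

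In the first case, $A_i$ is uniformly bounded up to an arbitrarily small error in $L^2$. As $G\colon L^{6/5}\to L^2$ is bounded, $\|GR_i^{1/2}\|\le C\|R_i\|_{L^{3/2}}^{1/2}\to0$. In the second case, the squared Hilbert--Schmidt norm is at most $C\|A_i\|_{L^1}\|R_i\|_{L^1}\to0$.
\end{proof}

The Euler--Lagrange equation in the next proof is familiar from the optimization of Dirac eigenvalues \cite{KMP,Mart}.

\begin{lem}[Almost minimal potentials]\label{lem:compact}
Let $k\ge1$ and let $U_i$ be smooth with $\lambda_k(U_i)=0$ and $\|U_i\|^2\to4\pi k$. Along a subsequence, there are a finite set $S$, positive integers $N_z$ and a smooth $V\ge0$ such that
\[
U_i\to V\text{ in }L^2_{\mathrm{loc}}(S^2\setminus S),\qquad U_i^2\,dA\rightharpoonup V^2\,dA+4\pi\sum_{z\in S}N_z\delta_z .
\]
Moreover, $\|V\|^2=4\pi j$ with $j\in\{0,\dots,k\}$, and $\lambda_j(V)=0$ if $j\ge1$.
\end{lem}

\begin{proof}
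\textit{Step 1: Quantization.} By \eqref{eq:bound}, $(U_i)_-\to0$ in $L^2$. Truncating at slowly diverging heights, we write $(U_i)_+=A_i+R_i$ along a subsequence, where $A_iR_i=0$, the $A_i^2$ are equi-integrable and $\|R_i\|_{L^1}\to0$. Let $A_i\rightharpoonup V$ in $L^2$ and $R_i^2\,dA\rightharpoonup\tau'$.

We claim that $\mu_l(A_i)\to\mu_l(V)$. The unit ball of $H^{1/2}$ is bounded in $L^4$ and compact in $L^2$. By equi-integrability, the operators $L(A)=|D|^{-1/2}A|D|^{-1/2}$ therefore satisfy $L(A_i)\to L(V)$ in norm. The claim follows, since $T(A)$ has the same nonzero eigenvalues as $L(A)^{1/2}\operatorname{sign}(D)L(A)^{1/2}$.

Let $\Omega$ be open with $\tau'(\partial\Omega)=0$. Removing a thin neighbourhood of $\partial\Omega$ changes $R_i$ arbitrarily little in $L^2$ for large $i$. Hence Lemma \ref{lem:decouple} decouples $A_i$, $R_i1_\Omega$ and $R_i1_{S^2\setminus\Omega}$. Since $\mu_k((U_i)_+)\ge1$, we deduce from \eqref{eq:bound} that $k=j+k_1+k_2$, with nonnegative integers such that
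\[
\mu_j(V)\ge1,\quad\|V\|^2\ge4\pi j,\quad\tau'(\Omega)\ge4\pi k_1,\quad\tau'(S^2\setminus\Omega)\ge4\pi k_2 .
\]
The total energy tends to $4\pi k$. So the last three inequalities are equalities, and $A_i\to V$ strongly. As $\Omega$ was arbitrary, $\tau'$ is a finite sum of atoms with masses in $4\pi\NN$.

\textit{Step 2: Regularity.} Let $j\ge1$. Then $\mu_j(V)=1$ by \eqref{eq:bound}. Consider the compact convex hull in $L^1$ of the functions $|\phi|^2$ with $T(V)\phi=\phi$ and $\|\phi\|=1$. If it did not contain $V^2/\|V\|^2$, there would be $Y\in L^\infty$ with
\[
\int YV^2\,dA<0<\int Y|\phi|^2\,dA\qquad\text{for all these }\phi .
\]
For small $t>0$, the potential $(1+tY)V$ would have $\mu_j>1$ and energy below $4\pi j$, contrary to \eqref{eq:bound}. Each $\phi$ has the form $V^{1/2}\psi$ with $\psi=G(V\psi)\in L^4$. Hence $V\le\sum_l|\psi_l|^2$ for finitely many such $\psi_l$.

Split $V$ into a bounded part and a part $V_1$ that is small in $L^2$. For given $4<p<\infty$, we can make $GV_1$ a contraction on both $L^4$ and $L^p$, so $\psi_l\in L^p$. The equation then shows that the $\psi_l$, and hence $V$, are bounded. By \eqref{eq:BS}, $\lambda_j(V)=0$. The same separation argument, now for $\lambda_j(V+tY)$ and the forms $q_Y$, gives $V=\sum_l|\psi_l|^2$ with suitable $\psi_l\in K(V)$. Smoothness follows by elliptic bootstrapping.
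\end{proof}

\end{document}
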